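# Cube-Root Asymptotics for Breiman's Random Forests

Claude

*Autonomous unpublished manuscript*

**Abstract.** Confidence intervals for random forests rest on central limit theorems for modified forests, whose trees are honest and grown on small subsamples. We derive limit distributions for the unmodified algorithm, with CART splits, no honesty, and bootstrap samples or subsamples of size $s$. We take the minimum leaf size to grow polynomially faster than $s^{2/(d+2)}$, where $d$ is the number of features. The sampling error is then of cube-root type. The prediction is asymptotically normal if and only if $s/n\to0$, and the same condition is necessary and sufficient for the infinitesimal jackknife to be consistent. In particular, both properties fail for the bootstrap.

We prove this for bagged CART at every non-degenerate point of a smooth regression function. For forests with feature subsampling, we prove it for a range of leaf sizes and an open set of nearly linear regression functions. In that case the bias is also of smaller order, and the error is asymptotically an average of bagged isotonic regression errors. Subsampled forests then give valid confidence intervals for the regression function without honesty.

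## 1. Introduction

Predictions of random forests (Breiman, 2001) are often reported with error bars, built from a normal approximation and the infinitesimal jackknife. Wager (2014) asked what the limit distribution of a forest prediction is, and how its variance can be estimated. He justified these error bars for honest trees grown on a vanishing fraction of the data. The algorithm in common use has neither property. This paper answers both questions for that algorithm when its leaves are large, and finds that the answers change.

Suppose that we have training examples $Z_i=(X_i,Y_i)$, $i=1,\dots,n$, and a test point $x$. Each tree draws $s\le n$ examples, with or without replacement. Each node is offered a uniformly random set of $q$ of the $d$ features. Among the splits on these features that leave at least $k$ draws on each side, it takes one that most reduces the squared error. A node with no such split is a leaf, and predicts the mean of its labels.

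Write $\xi=(\xi_0,\xi_1,\dots)$ for the feature sets offered on the way to $x$, and $T_\xi$ for the prediction of the tree. With infinitely many trees, the forest predicts

$$\hat y_n=\mathbb E_*\bar T,\qquad \bar T=\mathbb E_\xi T_\xi, \tag{1}$$

where $\mathbb E_*$ averages over the resampling. Breiman's choice is $s=n$ with replacement. The case $q=d$ is bagged CART.

Our results come from comparing two sources of error. A leaf has sides of order $h=(k/s)^{1/d}$, and the noise in its labels contributes an error of order $k^{-1/2}$. Its faces are estimated split points, which fluctuate by about $(h/k)^{1/3}$. The second error dominates when $k\gg s^{2/(d+2)}$. It is a nonlinear function of the data, and resampling makes it linear only when $s/n\to0$.

### 1.1. Related Work

Normal limits for subsampled forests were obtained by Wager (2014), Mentch and Hooker (2016), Wager and Athey (2018) and Peng, Coleman and Mentch (2022). These results require honesty or a condition on the first-order projection of the tree. Cattaneo, Klusowski and Underwood (2023) and Shi et al. (2024) give Gaussian approximations for forests whose partitions ignore the labels. Variance estimators are studied by Efron (2014), Wager, Hastie and Efron (2014), Peng, Mentch and Stefanski (2021) and Xu, Zhu and Shao (2022).

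For forests with CART splits, the theory mostly concerns consistency and rates (Scornet, Biau and Vert, 2015; Chi et al., 2022; Klusowski and Tian, 2024). Chetverikov, Shaikh and Wilhelm (2026) show that the bootstrap forest is inconsistent with one feature and a fixed node size.

The closest work concerns a single split on a single feature. Bühlmann and Yu (2002) found its cube-root behavior and used it to study subagging. Banerjee and McKeague (2007) obtained the exact joint limit of the split point and the leaf means. We follow these fluctuations through trees of growing depth and through the average over features. Describing a resampled cube-root estimator by two Brownian motions is familiar from Abrevaya and Huang (2005) and Sen, Banerjee and Woodroofe (2010).

Arlot and Genuer (2014) showed that randomly placed cells reduce the bias of purely random forests. We show that feature subsampling can produce such a placement by itself. Mei et al. (2026) view population CART forests as allocation processes. Our Lemma 5 takes the same view and uses an exponential potential, in the spirit of Peres, Talwar and Wieder (2015).

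## 2. Statistics of Breiman's Forest

Throughout, the $Z_i$ are independent and identically distributed, $X$ is uniform on $[0,1]^d$, and $Y$ is bounded. The function $\mu(x)=\mathbb E[Y\mid X=x]$ is $C^4$, and $\sigma^2(x)=\operatorname{Var}[Y\mid X=x]$ is positive and Lipschitz. We assume that $s\to\infty$, and that $\limsup s/n<1$ when sampling without replacement. We write $\sigma_n^2=\operatorname{Var}[\hat y_n]$.

### 2.1. The Infinitesimal Jackknife

Let $N_i$ be the number of times that $Z_i$ is drawn. The infinitesimal jackknife is

$$\widehat V_{IJ}=c_n\sum_{i=1}^n\operatorname{Cov}_*[\bar T,N_i]^2 . \tag{2}$$

Here $c_n=1$ with replacement (Efron, 2014), and $c_n=n(n-1)/(n-s)^2$ without replacement (Wager and Athey, 2018).

### 2.2. Main Results

The first theorem concerns forests with feature subsampling. Its conditions on $\mu$, and the constant $\gamma$, are given in Section 2.3.

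**Theorem 1.** *Let $2\le q<d$, and let $\mu$ be nearly linear and interacting. There is an $\alpha_0>2/(d+2)$ such that the following holds for almost every $x$. Suppose that $k=s^{\alpha+o(1)}$ with $2/(d+2)<\alpha<\alpha_0$, and that $\log_2(s/k)$ stays at distance at least $\gamma$ from the integers. Then, for some $c>0$,*

$$\sigma_n^2\asymp\frac sn\Big(\frac hk\Big)^{2/3},\qquad \mathbb E\hat y_n-\mu(x)=O\Big(s^{-c}\Big(\frac hk\Big)^{1/3}\Big).$$

*(a) If $s/n\to0$, then*

$$(\hat y_n-\mathbb E\hat y_n)/\sigma_n\Rightarrow\mathcal N(0,1)\qquad\text{and}\qquad \widehat V_{IJ}/\sigma_n^2\to_p1 .$$

*(b) If $\liminf s/n>0$, then every subsequence has a further subsequence along which*

$$\Big((\hat y_n-\mathbb E\hat y_n)/\sigma_n,\ \widehat V_{IJ}/\sigma_n^2\Big)\Rightarrow(F,V).$$

*The variable $F$ has mean zero, variance one and $\mathbb E\exp(c|F|^3)<\infty$, so it is not Gaussian. The variable $V$ is not constant, and $\mathbb EV>1$.*

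*We may replace $\mathbb E\hat y_n$ by $\mu(x)$ in (b). We may also do so in (a) if $s=\lfloor n^\lambda\rfloor$ with $\lambda<1$ close enough to one. In that case, $\hat y_n\pm z\,\widehat V_{IJ}^{1/2}$ is an asymptotically valid normal confidence interval for $\mu(x)$.*

For bagged CART, the dichotomy needs no closeness to linearity and no upper bound $\alpha_0$.

**Theorem 2.** *Let $q=d\ge2$, and let $x$ be a regular point with volume constant $\kappa$. Suppose that $k=s^{\alpha+o(1)}$ with $2/(d+2)<\alpha<1$, and that $\log_2(\kappa s/k)$ stays bounded away from the integers. Then $\sigma_n^2\asymp(s/n)(h/k)^{2/3}$, and statements (a) and (b) of Theorem 1 hold.*

By convergence of types, no other centering and scaling gives a normal limit in case (b). Since $V$ is random, no constant correction factor repairs the infinitesimal jackknife.

**Remark: Accuracy.** The failure of normality occurs for accurate forests. In Theorem 1, the bootstrap forest has root mean squared error $n^{-(1+\alpha(d-1))/(3d)+o(1)}$. This is polynomially smaller than the rate $n^{-1/(d+2)}$ of an optimally tuned histogram.

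**Remark: Honesty.** We use the labels in the leaf only through the last statement of Lemma 8. That statement also holds if leaf means are computed from a second, disjoint subsample of size $s$. Thus honesty does not restore normality in case (b).

### 2.3. Population Trees

For a box $A$, let $h_j(A)$ be its $j$-th side length and $|A|$ its volume. Cut $A$ along feature $j$ at relative position $u\in(0,1)$. Given a distribution $Q$ of $(X,Y)$, let $\pi_Q$ be the conditional mass of the left child, and let $\bar Y_L,\bar Y_R$ be the mean labels of the children. CART maximizes the absolute value of

$$\Gamma_Q(A,j,u)=\sqrt{\pi_Q(1-\pi_Q)}\,(\bar Y_R-\bar Y_L).$$

We write $\Gamma_s$ when $Q$ is $P_s=s^{-1}\sum_iN_i\delta_{Z_i}$, and $\Gamma$ when $Q$ is the true distribution $P$. The *population tree* maximizes $|\Gamma|$ over the offered features and never stops. Its cell of depth $\ell$ containing $x$ is $A_\ell$.

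**Definition 1.** Fix $\gamma\in(0,1/2)$ and a vector $\theta$ with nonzero entries, such that no ratio $|\theta_i/\theta_j|$ with $i\ne j$ is an integer power of two. We call $\mu$ *nearly linear* if $\|a\mu+b-\theta\cdot x\|_{C^2}<\eta_0$ for some constants $a\neq0$ and $b$. Here $\eta_0=\eta_0(\theta,\gamma)$ is a sufficiently small constant. We call $\mu$ *interacting* if, for every $j$, there is an $i\ne j$ such that $\partial_i(\partial_j^2\mu/\partial_j\mu)$ has no zero on the cube.

These conditions are open in $C^4$. They hold for the logistic model $\mu(x)=1/(1+e^{-t\theta\cdot x})$ with any small fixed $t>0$, where $\partial_i(\partial_j^2\mu/\partial_j\mu)=-2t^2\theta_i\theta_j\mu(1-\mu)$.

**Definition 2.** Let $q=d$. A point $x$ is *regular* if:

- (A) Every $\partial_j\mu(x)$ is nonzero, and the cells $A_\ell$ shrink to $x$.
- (B) In each $A_\ell$, the maximizer $(j,u)$ of $|\Gamma|$ is unique, with nonzero second derivative in $u$. The ratio of the maximum to the best value for any other feature is bounded away from one.
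- (C) For large $\ell$, the distance from $x$ to each face of $A_\ell$ is at least $\ell^{-2}$ times the corresponding side length.

Condition (C) holds for almost every $x$, by Borel–Cantelli. If $\mu$ is nearly linear, almost every point is regular. At a regular point, Lemma 4 shows that the *volume constant* $\kappa=\lim2^\ell|A_\ell|$ exists and is positive.

### 2.4. The Limit Law

Let $\tau=1+(s-1)/n$ with replacement and $\tau=1$ without. Put

$$\beta_j=|\partial_j\mu(x)|,\qquad r=\big(\sigma^2(x)\,\tau h/k\big)^{1/3},\qquad \rho_n^2=s/(n\tau).$$

For a two-sided Brownian motion $W$ with variance $w|v|$, and a slope $\beta>0$, define

$$\mathcal A(a)=\operatorname*{argmin}_v\big\{W(v)+\beta w(v-a)^2/4\big\}. \tag{3}$$

For each $a$, the minimizer is almost surely unique, and $\mathcal A(a)-a$ has the law of $(16/(\beta^2w))^{1/3}\mathbb C$. Chernoff's variable $\mathbb C$ is symmetric, has a density, and satisfies $\mathbb E\exp(c|\mathbb C|^3)<\infty$ for some $c>0$ (Groeneboom, 1989). The map $\mathcal A$ is nondecreasing, so $\mathbb E|\mathcal A(a)-\mathcal A(a')|=|a-a'|$.

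In the setting of Theorem 1, take independent white noises $W_1,\dots,W_d$ on $\mathbb R\times\mathbb R^{d-1}$. For a box $S\subset\mathbb R^{d-1}$, let $W_{j,S}(v)$ be the signed mass of $(0,v]\times S$. Let $I_j(S)$ be the slope at zero of the greatest convex minorant of

$$v\mapsto 2W_{j,S}(v)/|S|+\beta_jv^2/2.$$

This is the limiting error of an isotonic regression along feature $j$, with the noise doubled. We set

$$\mathcal T=\sum_{j=1}^d\int I_j(S)\,\nu_j(dS). \tag{4}$$

Here $\nu_j$ is the limit law, under $\xi$, of the cross-section of the nearest population cut along feature $j$ that bounds the leaf of $x$. The cross-section is centered at $x$ and scaled by $1/h$.

In the setting of Theorem 2, number the cuts on the branch through $x$ upward from the leaf. Give the $m$-th cut an independent map $\mathcal A_m$ of the form (3). Its slope is that of its feature, and $w_m$ is its limiting cross-sectional area in units of $h^{d-1}$. Its displacement is $\mathcal A_m(V')$, where $V'$ is the mean displacement of the two parallel faces of the cell being cut. The $w_m$ grow geometrically, so this recursion converges when started from zero at higher and higher levels. If $V_j^\pm$ are the displacements of the faces of the leaf, we set

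$$\mathcal T=\sum_{j=1}^d\beta_j(V_j^-+V_j^+)/2. \tag{5}$$

In both settings, $\mathcal T$ is a function of a Gaussian noise $W$. For $0<\rho<1$, write $W=\rho W^0+\sqrt{1-\rho^2}\,W^1$ with independent copies $W^0$ and $W^1$. These represent the data and the resampling. Let $(G_l)$ be an orthonormal basis of the linear functionals of $W^1$, and define

$$\mathcal F_\rho=\frac{\mathbb E[\mathcal T\mid W^0]}{\rho},\qquad \mathcal V_\rho=\frac{1}{1-\rho^2}\sum_l\mathbb E[\mathcal TG_l\mid W^0]^2 .$$

Let $\mathcal F_0$ be the projection of $\mathcal T$ on the linear functionals of $W$, and let $\mathcal V_0=\operatorname{Var}\mathcal F_0$.

**Theorem 3.** *In the setting of Theorem 1 or 2, every subsequence has a further subsequence along which the geometric limits above exist, $\rho_n\to\rho\in[0,1)$, and*

$$\Big(\frac{\hat y_n-\mathbb E\hat y_n}{\rho_nr},\ \frac{\widehat V_{IJ}}{\rho_n^2r^2}\Big)\Rightarrow(\mathcal F_\rho,\mathcal V_\rho),\qquad \frac{\sigma_n^2}{\rho_n^2r^2}\to\operatorname{Var}\mathcal F_\rho .$$

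For Breiman's bootstrap, $\rho^2=1/2$.

## 3. Theoretical Development

A Hájek projection argument shows that a forest is close to a sum of independent terms. This is false here when $s/n$ is bounded below. We instead approximate $\bar T$ by a nonlinear function of finitely many sums, and then compute the effect of resampling on such functions. All proofs are in the Appendix.

After reflecting coordinates, we may assume that $\partial_j\mu(x)=\beta_j$. Constants $c,C>0$ do not depend on $n$ or $\xi$. We write $a\lesssim b$, or $a=\tilde O(b)$, if $|a|\le(\log s)^Cb$. A quantity is *negligible* if it is $O(s^{-c})$. In particular,

$$\delta:=r/h\asymp(kh^2)^{-1/3}\ \text{ is negligible},\qquad k^{-1/2}\asymp r\delta^{1/2}.$$

We write $\varepsilon=Y-\mu(X)$, and $\bar\mu_A$ for the mean of $\mu$ over $A$. A *$j$-face* is a face orthogonal to feature $j$. We offer the same set $\xi_\ell$ to all nodes of depth $\ell$, which does not change (1). A population cell is *relevant* if we are in the setting of Theorem 1, or if it contains $x$.

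### 3.1. The Geometry of Population Cells

Let $a_j(\ell)$ be the number of cuts along feature $j$ among the first $\ell$ cuts of a branch. The first lemma says that population cuts are stable and close to midpoints.

**Lemma 4.** *There is an $\eta>0$ with the following property. Let $A$ be a relevant cell that is split along $j$. Let $A'$ be obtained by moving each face by at most $\eta$ times the corresponding side length.*

*(i) The function $|\Gamma(A',j,\cdot)|$ has a unique maximizer $u(A')\in[c,1-c]$. At any $u$, it is below its maximum by at least $ch_j(A)(u-u(A'))^2$. Every other offered feature is below this maximum by at least $ch_j(A)$.*

*(ii) We have $u(A)=1/2+O(h_j(A))$. Moreover, $|u(A')-u(A)|$ is at most $C$ times the largest displacement of a face.*

*(iii) The quantity $\log(2^{a_j(\ell)}h_j(A_\ell))$ is within $O(h_j(A_\ell))$ of a bounded limit $\log\kappa_j$. The selected feature satisfies $a_j\le a_i+C$ for every offered $i$.*

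*If $\mu$ is nearly linear, then $2^{a_j}h_j=1+O(\eta_0)$, and the selected feature is the offered maximizer of $|\theta_j|2^{-a_j}$. In particular, it depends only on $\xi$.*

Put $D=\lfloor\log_2(\kappa s/k)\rfloor$, with $\kappa=1$ in Theorem 1. Relevant cells of depth $D$ have volume between $(1+c)k/s$ and $(2-c)k/s$, so they play the role of leaves. We measure the elongation of cells by

$$U_\ell=\max_j|a_j(\ell)-\ell/d|,\qquad K=\max_{\ell\le D}\Big\{U_\ell-\frac{D-\ell}{8d}\Big\}.$$

**Lemma 5.** *We have $\mathbb E_\xi e^{3U_\ell/2}\le C$ for all $\ell$, and $\mathbb E_\xi e^{3K/2}\le C$. If $q=d$, then $K$ is bounded.*

We will use the fact that $e^{3/2}>4$.

When $\mu$ is interacting, the position of a cut depends slightly on the order of the earlier cuts. Different trees therefore produce grids with slightly different spacings, and at the scale of a leaf these grids are out of phase. The next two lemmas make this precise. Both assume that $2\le q<d$ and that $\mu$ is nearly linear and interacting.

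**Lemma 6.** *For every $j$ and $t>0$,*

$$\int\sup_y\mathbb P_\xi\big[|\kappa_j(x,\xi)-y|\le t\big]\,dx\le Ct^c.$$

**Lemma 7.** *There is a $c_0>0$ such that, for almost every $x$ and all large $\ell$, we can couple $(\xi_0,\dots,\xi_{\ell-1})$ with a random box $\tilde A$ as follows. The relative position of $x$ in $\tilde A$ is uniform, and is independent of $a(\ell)$ and the side lengths of $\tilde A$. Except with probability $2^{-c_0\ell}$, each face of $\tilde A$ is within $2^{-c_0\ell-\ell/d}$ of the corresponding face of $A_\ell$.*

### 3.2. Sample Trees

The natural scale for the displacement of a $j$-face at depth $\ell$ is

$$b_{\ell,j}=\Big(\frac{\sigma^2(x)\,\tau\,h_j(A_\ell)}{s|A_\ell|}\Big)^{1/3}.$$

It is nondecreasing in $\ell$. With $m=D-\ell$, Lemma 4 gives

$$b_{\ell,j}\le Cr\,2^{K/3-m/8},\qquad b_{\ell,j}/h_j(A_\ell)\le C\delta\,2^{2K/3}. \tag{6}$$

The same definitions apply to every relevant branch. We compare sample and population cells that are reached by the same left–right choices.

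**Lemma 8.** *There is an event $\Omega$, with $\mathbb P[\Omega^c]=O(s^{-p})$ for every $p$, on which the following holds for all $\xi$.*

*If $2^K\le1/\delta$, then on every relevant branch the sample tree selects the same features as the population tree and stops at depth $D$. Its $j$-faces at depth $\ell$ are displaced by $\tilde O(b_{\ell,j})$.*

*If $2^K>1/\delta$, then $|T_\xi-\mu(x)|\lesssim r4^K$.*

*In both cases, $T_\xi$ is within $\tilde O(k^{-1/2})$ of the mean of $\mu$ over the sample leaf.*

The displacements are driven by the noise near the cuts. For a cut along $j$ at $t$, with cross-section $S$, put

$$G_n(t,S;v)=\frac{1}{h^{d-1}r^2}\,P_s\Big[\varepsilon\,1\{X_{-j}\in S\}\big(1\{X_j\le t+rv\}-1\{X_j\le t\}\big)\Big]. \tag{7}$$

Near $x$, its variance is asymptotic to $w|v|$, where $w=|S|/h^{d-1}$.

Fix $c_1\in(0,1/2]$ and let $\ell_1=D-\lceil c_1D\rceil$. For given $\xi$ and $j$, we define *Gaussian displacements* on the branch through $x$. The faces of $A_{\ell_1}$ have displacement zero. A later cut along $j$ has displacement $V=\mathcal A(V')$, where $V'$ is the mean displacement of the two $j$-faces of the cell being cut. Each cut uses an independent copy of (3), with its own $w$. The differences $V-V'$ are then independent multiples of Chernoff variables. Hence each $V$ is symmetric, and $\|V\|_p\le C_p2^{K/3-m/8}$ for a cut at depth $D-m$.

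**Lemma 9.** *Let $2^K\le1/\delta$ and fix $j$. The Brownian motions can be coupled with the sample so that, for each $j$-face of $A_D$, the sample displacement $\Delta$ satisfies*

$$\|1_\Omega\,\Delta/r-V\|_4\le C2^{K/3}s^{-c}.$$

*For bounded $K$ and $m$, the Brownian motion of a cut at depth $D-m$ differs from its process (7) by $o_p(1)$, uniformly on compact sets.*

### 3.3. From Trees to Forests

Call $G_n=(s\tau)^{-1/2}\sum_iN_if_n(Z_i)$ a *linear statistic* if $f_n$ takes values in a fixed Euclidean space, $Pf_n=0$, $\|f_n\|_\infty=o(\sqrt s)$, and the covariance of $f_n$ converges to some $\Sigma$. Finite collections of the variables (7) are examples, provided that their covariances converge.

**Definition 3.** A function $T_n$ of the counts and the drawn examples has *Brownian limit* $\mathcal T$ if the following holds for every $\eta>0$. There are a linear statistic $G_n$, a vector $G$ of linear functionals of $W$ with covariance $\Sigma$, and a trigonometric polynomial $\varphi$ such that

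$$\|\mathcal T-\varphi(G)\|_2\le\eta,\qquad\limsup\|T_n-\varphi(G_n)\|_2\le\eta .$$

**Proposition 10.** *Every subsequence has a further subsequence along which the following holds. In Theorem 2, $(\bar T-\bar\mu_{A_D})/r$ has Brownian limit (5). In Theorem 1, $(\bar T-\mu(x))/r$ has Brownian limit (4). Moreover, in Theorem 1, $(\mathbb E\bar T-\mu(x))/r$ is negligible along the whole sequence.*

**Lemma 11.** *Suppose that $(\bar T-m_n)/r$ has Brownian limit $\mathcal T$ for some constants $m_n$, and that $\rho_n\to\rho<1$. Then the convergence statements of Theorem 3 hold.*

**Lemma 12.** *For (4) and (5), we have $0<\operatorname{Var}\mathcal F_\rho<\infty$ for all $\rho\in[0,1)$. If $\rho>0$, then $\mathbb E\exp(c|\mathcal F_\rho|^3)<\infty$ for some $c>0$, the variable $\mathcal V_\rho$ is not constant, and $\mathbb E\mathcal V_\rho>\operatorname{Var}\mathcal F_\rho$.*

Proposition 10 and Lemma 11 prove Theorem 3. Since $\mathcal F_0$ is Gaussian and $\mathcal V_0=\operatorname{Var}\mathcal F_0$, Lemma 12 then gives the order of $\sigma_n$ and statements (a) and (b). The bias in Theorem 1 is $O(s^{-c}(n/s)^{1/2}\sigma_n)$, which gives the claims about centering. This proves Theorems 1 and 2.

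## 4. Conclusion

In the regime studied here, the sampling error of a random forest comes from its split points. Its variance exceeds the local-averaging variance $1/(nh^d)$ by the diverging factor $(kh^2)^{1/3}$. The usual normal approximation and variance estimate are correct exactly when $s/n\to0$, and they do not need honesty.

Our results do not cover leaves smaller than $s^{2/(d+2)}$, where the last splits are driven by noise. In particular, they do not cover fully grown trees. For $q<d$, we have also not treated $q=1$, regression functions far from linear, or the best value of $\alpha_0$.

## Appendix: Proofs

### Proof of Lemma 4

Let $\psi(v)$ be the mean of $\mu$ over the cross-section of $A$ at relative position $v$. Then $\Gamma(A,j,u)=h_j\sqrt{u(1-u)}\,\omega$, where

$$h_j\,\omega=\int_0^1\big[\psi(u+(1-u)w)-\psi(uw)\big]\,dw .$$

Write the bracket as an integral of $\psi'$. This shows that $2\omega$ is a weighted mean of $\partial_j\mu$ over $A$. It also shows that $\omega$ has bounded derivatives up to order three in $u$ and in the endpoints of $A$, and that its $u$-derivatives are $O(h_j)$. On $[1/4,3/4]$, the first two $u$-derivatives are at most $Ch_j\|\partial_j^2\mu\|_\infty$, as we see by subtracting a linear function from $\psi$.

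Suppose that $\mu$ is nearly linear, or that $A$ is a small cell around a regular point. Then $|\Gamma|$ is a small perturbation of a multiple of $\sqrt{u(1-u)}$, and is strictly concave on $[1/4,3/4]$. Its maximum is close to $|\partial_j\mu|h_j/4$. The statements about $u(A')$ follow from the implicit function theorem. For the finitely many other cells around a regular point, we use Definition 2 and compactness.

Each cut along $j$ multiplies $h_j$ by $1/2+O(h_j)$, and by $1/2+O(\eta_0h_j)$ in the nearly linear case. This gives the claims about side lengths. Comparing the maxima gives the claims about the selected feature. The gap between features comes from Definition 2 or from the condition on $\theta$. It persists for $A'$, because the maximum for feature $i$ changes by only $O(\eta h_i)$. ∎

### Proof of Lemma 5

The case $q=d$ follows from Lemma 4(iii). In general, sort the numbers $\ell/d-a_j(\ell)$ as $y_1\ge\dots\ge y_d$, and put $S_i=y_1+\dots+y_i$. Then $S_0=S_d=0$ and $U_\ell=\max(S_1,S_{d-1})$. Define

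$$t_i=\frac{2\,i(d-i)}{3(d-1)},\qquad\Lambda=\sum_{i=1}^{d-1}e^{S_i/t_i}\ \ge\ e^{3U_\ell/2}.$$

Suppose that $y_i-y_{i+1}$ exceeds a large constant $C_0$. If one of the top $i$ features is offered, one of them is selected, and $S_i$ changes by $i/d-1$. Otherwise $S_i$ changes by $i/d$. This has probability at most $u^2$, where $u=1-i/d$. With $z=1/t_i\le3/2$, the $i$-th term of $\Lambda$ is multiplied in expectation by at most

$$e^{-zu}\big[1+(e^z-1)u^2\big]<1 .$$

The inequality holds because $(e^w-1)/w^2$ is strictly decreasing on $(0,3/2]$.

Suppose instead that $y_i-y_{i+1}\le C_0$. Then

$$2S_i\le S_{i-1}+S_{i+1}+C_0\le(t_{i-1}+t_{i+1})\log\Lambda+C_0.$$

By strict concavity of $t_i$, the $i$-th term is at most $C\Lambda^{1-c}$, both before and after the step.

Together, the two cases give

$$\mathbb E[\Lambda_{\ell+1}\mid\text{past}]\le(1-c)\Lambda_\ell+C. \tag{8}$$

This proves the first bound. Summing it over $\ell\le D$ with weights $e^{-3(D-\ell)/(16d)}$ proves the second. ∎

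### Proof of Lemma 6

The first-order condition for a population cut is $\psi(u)=(\bar Y_L+\bar Y_R)/2$. Since $u-1/2=O(h_j)$, Taylor expansion turns this into

$$\psi'(1/2)(u-1/2)/2-\psi''(1/2)/24=O(h_j^4).$$

With $g_j=\partial_j^2\mu/\partial_j\mu$, we obtain

$$u(A)=\frac12+\frac{h_j(A)}{12}\Big(g_j(\text{center of }A)+O(\operatorname{diam}(A)^2)\Big). \tag{9}$$

Fix $j$, and take $i$ from Definition 1. Since $q<d$, we can fix a set $Q$ of $q-1$ other features. Say that there is a *switch* at depth $\ell$ if:

- $U_\ell\le C_1$, for a large constant $C_1$;
- $i$ and $j$ have the two largest values of $|\theta_l|2^{-a_l(\ell)}$; and
- $\{\xi_\ell,\xi_{\ell+1}\}=\{Q\cup\{i\},Q\cup\{j\}\}$.

Exchanging $\xi_\ell$ and $\xi_{\ell+1}$ at a switch reverses the order of these two cuts. It changes no later choice of feature.

By (8), the Markov chain $(a_l(\ell)-\ell/d)_l$ returns to a finite set at times with exponential tails. From each state of that set, a switch can be reached in boundedly many steps. Indeed, we can withhold $i$ and always offer the best other feature, until $i$ and $j$ are on top. Hence, except with probability $Ce^{-cl}$, there are at least $cl$ switches at depths in $[8l,9l]$.

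Fix a large integer $M$. Some residue class modulo $M$ then contains $cl/M$ of these switches. By a union bound, we may fix the class. Exchanges at its switches preserve both this set of switches and the law of $\xi$. They divide the sequences $\xi$ into orbits, each with at least $2^{cl/M}$ equally likely members.

Take two members of an orbit. Suppose that they first differ at depth $\ell$, and put $H=2^{-\ell/d}$. We compare cells that are reached by the same left–right choices along each feature.

In one tree, the cut along $j$ is made after the center has moved by about $h_i/4$ along $i$. By (9), after the two cuts, the values of $\log h_j$ differ by at least $cH^2$, while all endpoints differ by $O(H^3)$. A later exchange at scale $H'$ changes $\log h_j$ by $O(H'^2)$ and the endpoints by $O(H'^3)$. By Lemma 4(ii), a cut along any feature $j'$ multiplies existing endpoint differences by at most $1+Ch_{j'}$. These factors have bounded product, so the endpoint differences remain $O(H^3)$. Thus, at depth $20l$, the values of $\log h_j$ differ by at least

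$$cH^2-C4^{-M/d}H^2-ClH^3\ \ge\ cH^2/2$$

when $M$ and $l$ are large.

Put $p=2^{-l/d}$, so that $H^2\ge p^{18}$ and $H^3\le p^{24}$. Call $(x,\xi)$ *good* if $U_{20l}\le l/d$ and $x$ is farther than $Cp^{24}$ from the boundary of $A_{20l}$. For uniform $x$, this fails with probability $O(p^c)$. For a good pair, $x$ makes the same left–right choices up to depth $20l$ throughout the orbit. Deeper cuts change $\log\kappa_j$ by only $O(p^{19})$.

So the values of $\kappa_j$ at two good members of an orbit are at least $cp^{18}$ apart. An interval of length $p^{19}$ contains at most one of them. Its probability is therefore at most $C2^{-cl/M}$, plus the probability of the exceptional events. Integrating over $x$ proves the lemma. ∎

### Proof of Lemma 7

Put $p=2^{-\ell/d}$ and $\ell'=\lceil3\ell/4\rceil$. By Lemma 5, except with probability $O(p^c)$, both $U_{\ell'}$ and $U_\ell$ are at most $\ell/(100d)$. The sides at depth $\ell'$ are then between $cp^{0.76}$ and $Cp^{0.74}$. Let $\kappa_j^\circ=2^{a_j(\ell')}h_j(A_{\ell'})$, so that $\kappa_j^\circ=\kappa_j+O(p^{0.74})$.

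Let $\vartheta(x,\xi)$ be the relative position of $x$ in $A_\ell$. By Lemma 4(ii), the cuts inside a cell of depth $\ell'$ are dyadic up to $O(p^{1.48})$. On each such cell, therefore,

$$\vartheta_j=2^{a_j(\ell)}x_j/\kappa_j^\circ+\text{constant}+O(p^{0.47})\pmod 1 .$$

Let $f$ be any function of $(a(\ell),\kappa^\circ)$ with $|f|\le1$. Let $\zeta\in\mathbb Z^d$ satisfy $0<|\zeta|_\infty\le p^{-0.1}$. We claim that

$$\int\big|\mathbb E_\xi\,f\,e^{2\pi i\zeta\cdot\vartheta}\big|^2dx\le Cp^c. \tag{10}$$

Write the square using two independent copies of $\xi$, and choose $j$ with $\zeta_j\ne0$. Tile $[0,1]^d$ by cubes of side about $p^{7/8}$. All but a fraction $O(p^{0.1})$ of these cubes lie in a single cell of depth $\ell'$ for both trees.

By Lemma 6, the two values of $\kappa_j^\circ$ differ by at least $p^{0.05}$, outside a set of joint measure $O(p^c)$. Both values are close to one, and $2^{a_j(\ell)}\ge p^{-0.99}$. So the two frequencies $2^{a_j(\ell)}/\kappa_j^\circ$ differ by at least $cp^{-0.94}$. Integrating in $x_j$, the mean of the integrand over such a cube is $O(p^{0.94-7/8}+p^{0.37})$. This proves (10).

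Now round $\kappa^\circ$ to a grid of mesh $1/J$. Let $f$ range over the indicators of the $O(\ell^dJ^d)$ possible values of $a(\ell)$ and the rounded vector. Let $\mathcal W_1$ denote the Wasserstein distance on the torus. Smoothing Lipschitz test functions with the Fejér kernel gives

$$\sum_f\mathbb P_\xi[f=1]\;\mathcal W_1\big(\mathcal L(\vartheta\mid f=1),\text{uniform}\big)\le\frac{C\log J}{J}+C\sum_f\sum_{0<|\zeta|_\infty\le J}\big|\mathbb E_\xi fe^{2\pi i\zeta\cdot\vartheta}\big| .$$

Take $J$ to be a small power of $1/p$. By (10), the integral of the right side over $x$ is $O(p^c)$. By Markov's inequality and Borel–Cantelli, the left side is at most $p^{c/2}$ for almost every $x$ and all large $\ell$.

Given each value of $f$, couple $\vartheta$ optimally with a uniform variable. Let $\tilde A$ contain $x$ at this uniform relative position, and let its sides be $2^{-a_j(\ell)}$ times the rounded values of $\kappa_j^\circ$. The lemma follows after we discard three events of exponentially small probability: the coupled variables are far apart, the uniform variable is close to the boundary of the unit cube, or $U_\ell$ exceeds a small multiple of $\ell$. ∎

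### Proof of Lemma 8

Let $\Omega$ be the event that, for every box $R$,

$$|(P_s-P)1_R|+|P_s\varepsilon1_R|\lesssim\sqrt{|R|/s}+1/s,$$

$$|(P_s-P)(\mu-\bar\mu_R)1_R|\lesssim\operatorname{diam}(R)\sqrt{|R|/s}+1/s .$$

For boxes with endpoints on a grid of mesh $1/s$, these bounds hold with the required probability by Bernstein's inequality and a union bound. With replacement, we apply the inequality once to the data and once to the resampling. Any other box differs from a grid box by at most $2d$ slabs of width $1/s$.

On $\Omega$, a box with sample mass at least $k/s$ has a mean label within $\tilde O((s|R|)^{-1/2})$ of $\bar\mu_R$. Its mass has relative error of the same order. This proves the last statement of the lemma.

*One split.* Let $A$ be a relevant cell of depth $\ell<D$ that is split along $j$. Put $n_A=s|A|$ and

$$\delta_\ell=\max_i b_{\ell,i}/h_i(A).$$

Suppose that $\delta_\ell\le C\delta^{1/3}$, and that the sample cell $A'$ is as in Lemma 4. The preceding estimates give $|\Gamma_s-\Gamma|\lesssim n_A^{-1/2}$ over all admissible splits of $A'$. This is a negligible multiple of $h_j(A)$. The split at $u'=u(A')$ is admissible. By Lemma 4(i), the sample tree therefore selects $j$, at a position $u'+o(1)$. We may assume that $\Gamma>0$ there.

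Write $\Gamma_Q=B_Q/\sqrt{\pi_Q(1-\pi_Q)}$, where $B_Q=Q[(\bar Y_{A'}-Y)1_L]/Q(A')$ and $L$ is the left child. Let $R$ be the slab between $u'$ and $u'+y$, and put

$$e(y)=|y|\,n_A^{-1/2}+\operatorname{diam}(A)\sqrt{|y|/n_A}+1/n_A .$$

On $\Omega$, the increment of $B_{P_s}-B_P$ across $R$ is

$$-\operatorname{sgn}(y)\,P_s(\varepsilon1_R)/P_s(A')+\tilde O(e(y)).$$

The increment of $\pi_{P_s}-\pi_P$ is $\tilde O(\sqrt{|y|/n_A}+1/n_A)$. The two differences themselves are $\tilde O(n_A^{-1/2})$, while $B_P$ and its derivative are $O(h_j)$. Hence, for small $y$,

$$(\Gamma_s-\Gamma)(u'+y)-(\Gamma_s-\Gamma)(u')=-\frac{\operatorname{sgn}(y)\,P_s(\varepsilon1_R)}{P_s(A')\sqrt{\pi_{P_s}(1-\pi_{P_s})}}+\tilde O(e(y)). \tag{11}$$

At the sample maximizer, (11) and Lemma 4(i) give $h_jy^2\lesssim\sqrt{|y|/n_A}+1/n_A$. Thus the sample threshold is within $\tilde O(b_{\ell,j})$ of the population threshold $t(A')$ of the box $A'$.

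*Induction.* Let $\Lambda_\ell$ be the largest displacement at depth $\ell$, where $i$-faces are measured in units of $b_{\ell,i}$. Let $\Delta^\pm$ be the displacements of the two $j$-faces. By Lemma 4(ii), and since $h_jb_{\ell,i}\le h_j^{2/3}b_{\ell,j}$,

$$t(A')-t(A)=\tfrac12(\Delta^-+\Delta^+)+O\big(h_j^{2/3}\Lambda_\ell b_{\ell,j}\big). \tag{12}$$

It follows that $\Lambda_{\ell+1}\le(1+Ch_j^{2/3})\Lambda_\ell+\tilde O(1)$. The factors have bounded product and $D=O(\log s)$, so $\Lambda_\ell\lesssim1$. The induction continues as long as $\delta_\ell\le C\delta^{1/3}$. If it reaches depth $D$, the cell holds fewer than $2k$ draws and is a leaf. By (6), this always happens when $2^K\le1/\delta$.

Now let $2^K>1/\delta$, and follow the sample branch through $x$. If the induction reaches depth $D$, the leaf has diameter at most $Ch2^K\le Cr4^K$. Otherwise it stops at some depth $\ell=D-m$. The shortest side at that depth is

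$$O\big(\delta_\ell^{-3/2}n_A^{-1/2}\big)=O(r2^{-m/2}).$$

The diameter is at most $C4^{K+m/(8d)}$ times this, so it is again at most $Cr4^K$. The sample leaf lies inside the sample cell at that depth, which proves the bound. ∎

### Proof of Lemma 9

We use Yurinskii's coupling (Pollard, 2002, Chapter 10, Theorem 10). It applies to a sum of independent centered vectors $\zeta_i\in\mathbb R^J$. For each $t>0$, the sum can be coupled within distance $3t$ of a Gaussian vector with the same covariance. The failure probability is at most $CB(1+|\log B|/J)$, where $B=Jt^{-3}\sum_i\mathbb E|\zeta_i|^3$.

Consider a cut along $j$ at depth $\ell\ge\ell_1$, with threshold $t$ and cross-section $S$. Put

$$b=b_{\ell,j}=rw^{-1/3},\qquad H_\ell(v)=w^{-1/3}G_n(t,S;w^{-1/3}v).$$

Let $L$ be a large power of $\log s$. The diameter of $A_\ell$ is negligible, and the relative displacements of its faces are $\tilde O(\delta^{1/3})$. By the proof of Lemma 4,

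$$\Gamma(u')-\Gamma(u'+y)=h_j(A')\,y^2\big(\beta_j/2+O(\operatorname{diam}A_\ell+|y|)\big).$$

On $\Omega$, replacing the sample cross-section by $S$ changes $H_\ell$ by $\tilde O(\delta^{1/6})$ on $|v|\le L$. Combine these facts with (11) and (12). If the sample threshold is $t+b\hat v$, then $\hat v$ minimizes

$$H_\ell(v)+\beta_j(v-v')^2/4,\qquad|v|\le L, \tag{13}$$

up to a negligible error. Here $bv'$ is the mean displacement of the two $j$-faces.

The windows $|v|\le L$ of different cuts along $j$ are disjoint. Place a grid of mesh $s^{-c'}$ in each, with $c'$ small. On $\Omega$, the oscillation of $H_\ell$ between grid points is negligible. Now condition on the counts. The $i$-th example contributes $O(N_ib)$ to each grid value, and $b$ is negligible. The covariances are those of independent standard Brownian motions, up to negligible errors. This uses the Lipschitz property of $\sigma^2$, and the fact that $\sum N_i^2$ has mean $s\tau$ and variance $O(s)$.

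Yurinskii's coupling therefore gives independent Brownian motions within negligible distance of the $H_\ell$, outside an event of negligible probability. So (13) holds with these Brownian motions and a negligible error $e$.

Let $\mathcal A$ be the corresponding map (3) with $w=1$. Suppose that $v'\le a$, and compare the objective at $\hat v$ and at $\mathcal A(a+\sqrt e)$. Adding the two optimality inequalities gives

$$\hat v\le\mathcal A(a+\sqrt e)+2\sqrt e/\beta_j .$$

There is a symmetric lower bound. Use these two maps to define upper and lower recursions, started from $\pm\tilde O(b_{\ell_1,j})$. They stay inside the windows except with negligible probability, and they enclose both the sample and the Gaussian displacements.

At each step, the argument of $\mathcal A$ is independent of $\mathcal A$, and $\mathbb E\mathcal A(a)=a$. The expected gap between the two recursions is therefore

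$$\tilde O\Big(b_{\ell_1,j}+\sqrt e\sum_\ell b_{\ell,j}\Big)\le Cr2^{K/3}s^{-c}.$$

Both $1_\Omega\Delta/r$ and $V$ have $L^8$ norm $\tilde O(2^{K/3})$. Interpolation gives the $L^4$ bound. ∎

### Proof of Proposition 10

Since $T_\xi$ is bounded, we may ignore $\Omega^c$.

We first record a consequence of Lemma 9 for bounded $K$. Starting the Gaussian recursion only $m_0$ levels above the leaf changes it by an amount that tends to zero with $1/m_0$. The truncated recursion is an almost surely continuous function of finitely many Brownian motions. It can be approximated in $L^2$ by a trigonometric polynomial in finitely many of their values. By the coupling, the same polynomial in the variables (7) approximates $\Delta/r$.

The variables (7) satisfy a joint central limit theorem, with covariances given by the normalized overlaps of their slabs. Hence the displacements of one or two trees converge to their Gaussian counterparts, jointly with any further variables (7). Parallel cuts at a distance much larger than $r$ have independent limiting noises. So do cuts along different features.

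In the setting of Theorem 2, condition (C) and Lemma 8 put $x$ in the sample leaf that corresponds to $A_D$. Thus

$$\bar T-\bar\mu_{A_D}=\sum_j\beta_j(\Delta_j^-+\Delta_j^+)/2+\tilde O(hr+k^{-1/2}).$$

Choose a subsequence along which, for every $m$, the feature and the side taken at depth $D-m$ are eventually constant and $w_m$ converges. The preceding approximation gives the Brownian limit (5).

We turn to the setting of Theorem 1.

*Step 1: An ideal grid.* Apply Lemma 7 at depth $\ell_1$, with $c_1$ small. Subdivide $\tilde A$ by exact halving, along the features selected at depths $\ell_1,\dots,D-1$. By Lemmas 4, 5 and 7, there is a $c_2>0$, not depending on $x$ or $\alpha$, such that the following hold except with probability $O(2^{-c_2D})$:

- All population cuts inside $A_{\ell_1}$, down to depth $D$, are within $2^{-c_2D}h$ of the ideal cuts. The point $x$ makes the same left–right choices in both grids.
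- The point $x$ is at distance at least $h$ from the boundary of $\tilde A$.
- We have $U_\ell\le(D-\ell)/(8d)$ for all $\ell\le\ell_1$, so that $K$ is determined by $a(\ell_1)$ and the later feature sets.

Choose $\alpha_0$ close enough to $2/(d+2)$ that $h$ and $2^{-c_2D}$ are both $O(\delta^{10})$.

Trees with $2^K>1/\delta$ contribute $\tilde O\big(r\,\mathbb E_\xi[4^K;\,2^K>1/\delta]\big)$ to $\bar T-\mu(x)$. By Lemma 5, this is a negligible multiple of $r$. Every other tree has error $O(h/\delta)$, so the exceptional event also contributes a negligible multiple of $r$. Outside that event, passing to the ideal grid changes positions by $O(\delta^9r)$, and the areas $w$ by factors $1+O(\delta^9)$.

We may therefore compute with the ideal grid and with $2^K\le1/\delta$. The position of $x$ is then uniform, and independent of $K$, the side lengths and the selected features.

*Step 2: A decomposition.* Let $x+\hat e$ be the center of the sample leaf. By Lemma 8 and Taylor's theorem,

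$$T_\xi-\mu(x)=\sum_j\beta_j\hat e_j+\tilde O(k^{-1/2}+h^2\delta^{-2}).$$

The error term is a negligible multiple of $r$.

Fix $j$, write $h_j=h_j(A_D)$, and let $x+e$ be the center of $A_D$. Suppose that the nearer $j$-face of $A_D$ lies at $x_j+rz$ and has displacement $\Delta$. The variable

$$\chi=1\{z+\Delta/r<0\}-1\{z<0\}$$

records whether this face crosses $x$. We write

$$\frac{\hat e_j}{r}=\frac{e_j}{r}+\frac{\Delta_j^-+\Delta_j^+}{2r}+\frac{h_j}{r}\,\chi+\mathrm{Rem}. \tag{14}$$

Say that $x$ is *near* an $i$-face if it is within $Lb_{D,i}$ of it, where $L$ is a large power of $\log s$. If $x$ is near no face, then $\mathrm{Rem}=0$. Crossing a $j$-face moves $x$ to the adjacent cell of the grid, which shifts the $j$-th coordinate of the center by $h_j\chi$. Crossing other faces does not shift that coordinate. So $|\mathrm{Rem}|\lesssim2^{K/3}$, unless $x$ is near both a $j$-face and another face. In that case, $|\mathrm{Rem}|\le Ch_j/r$.

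Given the grid, the events of being near an $i$-face are independent across $i$. They have probabilities $\tilde O(b_{D,i}/h_i)=\tilde O(\delta^{1/3})$. By (6), it follows that $\mathbb E_\xi|\mathrm{Rem}|\lesssim\delta^{1/3}$. Also, $\mathbb E_\xi e_j=0$ by uniformity.

We will repeatedly use the following fact. Under the weighted measure $(h_j/r)\,\mathbb P_\xi$, the variable $z$ has Lebesgue distribution on $[-h_j/2r,\,h_j/2r]$. The grid, the identity of the nearest cut, and the other coordinates of the position of $x$ keep their original law.

*Step 3: The bias.* The second term of (14) has negligible mean, by Lemma 9 and the symmetry of $V$.

Let $\chi^V$ be $\chi$ with $\Delta/r$ replaced by $V$. For any $t>0$, the two can differ only if $|\Delta/r-V|>t$ or $|z+V|\le t$. The range $|z|>L2^{K/3}$ contributes negligibly, by Lemma 8 and the tails of $V$. Integrating over $z$, Lemma 9 gives

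$$\mathbb E_\xi\big[(h_j/r)\,\mathbb E|\chi-\chi^V|\big]\lesssim s^{-c}/t+t.$$

This is negligible for $t=s^{-c/2}$. Finally, the law of $V$ is symmetric and does not depend on $z$. So $\mathbb E\chi^V$ is odd in $z$ and integrates to zero. This proves the claim about the bias.

*Step 4: The second term averages out.* Take two independent copies of $\xi$. By uniformity of the position of $x$, for every fixed $m_0$, their last $m_0$ cuts along $j$ are at mutual distances much larger than $r$, with probability tending to one. Their displacements are then asymptotically independent and centered. The $L^2$ norms are bounded by $C2^{K/3}$, so dominated convergence gives

$$\big\|\mathbb E_\xi(\Delta_j^-+\Delta_j^+)/r\big\|_2\to0 .$$

*Step 5: The third term.* Let $S$ be the cross-section of the nearest cut, centered at $x$ and scaled by $1/h$. This cut is the $l$-th most recent cut along $j$ with probability $2^{-l}$. Together with Lemma 5, this shows that the laws of $S$ are tight among non-degenerate boxes. Pass to a subsequence along which they converge to $\nu_j$.

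Let $\mathcal A_S$ be the map (3) built from $W_{j,S}$. Let $V'$ be the mean Gaussian displacement of the faces of the cell being cut, taken independent of $W_j$. Define

$$\tilde\chi=\mathbb P\big[\mathcal A_S(z+V')<0\mid W_j\big]-1\{z<0\},$$

$$J_n=\mathbb E_\xi[(h_j/r)\chi],\qquad\tilde J_n=\mathbb E_\xi[(h_j/r)\tilde\chi].$$

If the cut is at depth $D-m$, Lemma 9 and Markov's inequality bound $\|\chi\|_2$ and $\|\tilde\chi\|_2$ by

$$\min\big\{1,\ C2^{2K/3}(2^{-m/8}+s^{-c})^2z^{-2}\big\}.$$

So we may restrict $K$, $m$ and $|z|$ to bounded ranges, at an arbitrarily small cost in $L^2$.

By the definition of the convex minorant, $\mathcal A_S(a)<0$ for $a<I_j(S)/\beta_j$, and $\mathcal A_S(a)\geq0$ for larger $a$. Therefore

$$\int\big(1\{\mathcal A_S(z+V')<0\}-1\{z<0\}\big)\,dz=I_j(S)/\beta_j-V' .$$

Since $\mathbb EV'=0$ and $I_j(S)$ is $L^2$-continuous in $S$, we get

$$\beta_j\tilde J_n\to\int I_j(S)\,\nu_j(dS)\quad\text{in }L^2.$$

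It remains to compare $J_n$ with $\tilde J_n$. Take two independent copies of $\xi$ under the weighted measure. Their nearest cuts both lie within $O(r)$ of $x_j$, so they are driven by the same limiting noise $W_j$.

Their earlier cuts along $j$, among the last $m_0$ levels, lie at $x_j+lh_j+O(r)$ for bounded nonzero integers $l$. Such cuts in the two trees can be within $O(r)$ of each other only if the ratio of the two side lengths is within $o(1)$ of a fixed finite set. By Lemma 6, the law of $\kappa_j(x,\xi)$ has no atoms for almost every $x$. So this event has measure tending to zero.

Hence, in the limit, the two copies of $V'$ are independent of each other and of $W_j$. The limiting displacements have no atoms, so the indicators converge as well. This gives

$$\mathbb EJ_n^2-\mathbb E\tilde J_n^2\to0,\qquad\mathbb E[J_n\varphi(G_n)]-\mathbb E[\tilde J_n\varphi(G)]\to0 .$$

Here $\varphi$ is any trigonometric polynomial, $G_n$ consists of finitely many variables (7) with $t=x_j$ and fixed scaled cross-sections, and $G$ consists of the corresponding values of $W_j$.

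Choose $\varphi(G)$ close to $\int I_j\,d\nu_j$, and expand $\|\beta_jJ_n-\varphi(G_n)\|_2^2$. Summing over $j$ gives the Brownian limit (4). ∎

### Proof of Lemma 11

*Reduction to trigonometric polynomials.* Let $T$ be a function of the counts and the drawn examples. For fixed counts, let $T=\sum_IT_I$ be its ANOVA decomposition in the data (Efron and Stein, 1981). The term $T_I$ vanishes unless every index in $I$ is drawn, which has probability at most $(s/n)^{|I|}$. By Cauchy–Schwarz,

$$\operatorname{Var}[\mathbb E_*T]\le\sum_{I\ne\emptyset}(s/n)^{|I|}\,\mathbb ET_I^2\le2\rho_n^2\,\mathbb ET^2. \tag{15}$$

The counts have covariance matrix $v_n(\mathrm{Id}-\mathbf 1\mathbf 1^\top/n)$. Here $v_n=s/n$ with replacement, and $v_n=s(n-s)/(n(n-1))$ without. So $\widehat V_{IJ}[T]^{1/2}$ is a seminorm in $T$, and Bessel's inequality gives

$$\widehat V_{IJ}[T]\le c_nv_n\,\mathbb E_*T^2\le C\rho_n^2\,\mathbb E_*T^2.$$

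Likewise, $\mathcal F_\rho-\mathbb E\mathcal F_\rho$ and $\mathcal V_\rho^{1/2}$ are $L^2$-continuous in $\mathcal T$. It therefore suffices to treat $T=\varphi(G_n)$.

Let $G_n^0=n^{-1/2}\sum_if_n(Z_i)$. Then $G_n^0\Rightarrow\mathcal N(0,\Sigma)$ and $\mathbb E_*G_n=\rho_nG_n^0$. Given the data, $G_n-\rho_nG_n^0$ converges in law to $\mathcal N(0,(1-\rho^2)\Sigma)$, in probability. With replacement, this is Lindeberg's theorem. Without replacement, it is the theorem of Hájek (1960), by which Lindeberg's condition suffices for simple random sampling when $s$ and $n-s$ tend to infinity.

*The prediction.* For $\rho>0$, the claims about $\mathbb E_*\varphi(G_n)$ and its variance now follow, since $\varphi$ is bounded and Lipschitz.

For $\rho=0$, put $\varphi_0(g)=\varphi(g)-\mathbb E[\nabla\varphi(G)]\cdot g$. Expanding $\varphi_0(G_n)$ in its $i$-th summand, we see that its first-order ANOVA terms satisfy

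$$\sum_i\mathbb ET_{\{i\}}^2\le C\,\mathbb E\Big[\big|\mathbb E[\nabla\varphi_0(G_n)\mid N]\big|^2\sum_iN_i^2/s\Big]+C\|f_n\|_\infty^2/s .$$

The right side tends to zero. Indeed, $\sum N_i^2/s\to1$ in $L^1$, and $G_n$ is asymptotically $\mathcal N(0,\Sigma)$ given the counts. By (15), $\operatorname{Var}[\mathbb E_*\varphi_0(G_n)]=o(\rho_n^2)$. What remains is $\rho_n\,\mathbb E[\nabla\varphi(G)]\cdot G_n^0$. By Gaussian integration by parts, this gives the limit $\mathcal F_0$.

*The jackknife.* Put $C_i=\operatorname{Cov}_*[\varphi(G_n),N_i]$ and $f_i=f_n(Z_i)/\sqrt{s\tau}$. In both sampling schemes,

$$C_i-C_l=v_n\,\mathbb E_*\big[\varphi(G'+f_i)-\varphi(G'+f_l)\big].$$

Here $G'$ is a sum over $s-1$ draws, which exclude $i$ and $l$ when sampling without replacement. It can be coupled within $O(\max_i|f_i|)=o(1)$ of $G_n$. Hence, uniformly in $i$ and $l$,

$$C_i-C_l=v_n\big(\mathbb E_*\nabla\varphi(G_n)+o(1)\big)\cdot(f_i-f_l).$$

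Since $\sum C_i=0$, we have $\sum C_i^2=(2n)^{-1}\sum_{i,l}(C_i-C_l)^2$. Also, $c_nv_n^2n/(s\tau)\sim\rho_n^2$. Therefore

$$\widehat V_{IJ}/\rho_n^2=\big|\Sigma^{1/2}\,\mathbb E_*\nabla\varphi(G_n)\big|^2+o_p(1).$$

This converges, jointly with the prediction, to $|\Sigma^{1/2}\,\mathbb E[\nabla\varphi(G)\mid W^0]|^2$. By Gaussian integration by parts, that limit is $\mathcal V_\rho$. ∎

### Proof of Lemma 12

*Tails.* The variable $I_j(S)$ has the law of $(16\beta_j/|S|)^{1/3}\mathbb C$. By (6) and Lemma 5, $\int|S|^{-1/3}d\nu_j<\infty$. The variable (5) is a linear combination of Chernoff variables with summable coefficients. In both cases, convexity gives $\mathbb E\exp(c|\mathcal T|^3)<\infty$. For $\rho>0$, Jensen's inequality transfers this to $\mathcal F_\rho$.

*Positive variance.* Adding a nondecreasing function to $W$ in (3) can only decrease $\mathcal A(a)$. Suppose that we add $t\max(-1,\min(v,1))$. Then $\mathcal A(a)$ is eventually negative as $t\to\infty$, and eventually positive as $t\to-\infty$.

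For (4), let $U$ be the mass that $W_1$ gives to $[-1,1]^d$. For (5), let $U$ be the increment over $[-1,1]$ of the Brownian motion of the last cut. Given the part of $W$ orthogonal to $U$, the variable $\mathcal T$ is then a monotone, non-constant function of $U$. Hence $\operatorname{Cov}[\mathcal T,U]\ne0$.

Let $\mathcal T=\sum_{l\ge1}\mathcal T_l$ be the Wiener chaos expansion. We have just shown that $\mathcal T_1\neq0$. Moreover,

$$\operatorname{Var}\mathcal F_\rho=\sum_l\rho^{2l-2}\|\mathcal T_l\|_2^2,\qquad\mathbb E\mathcal V_\rho=\sum_ll\,\rho^{2l-2}\|\mathcal T_l\|_2^2 .$$

By its tails, $\mathcal T$ is not Gaussian, so $\mathcal T_l\ne0$ for some $l\ge2$. Thus $\mathbb E\mathcal V_\rho>\operatorname{Var}\mathcal F_\rho$ when $\rho>0$.

*Randomness of $\mathcal V_\rho$.* Let $\rho>0$. For $g$ in the Cameron–Martin space, put $g'=\rho g/\sqrt{1-\rho^2}$ and

$$\Phi(g)=\rho^{-1}\,\mathbb E\big[\mathcal T\exp\big(\langle g',W^1\rangle-|g'|^2/2\big)\mid W^0\big].$$

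Almost surely, $\Phi$ is smooth. For each $g$, the Cameron–Martin theorem gives $|\nabla\Phi(g)|^2=\mathcal V_\rho(W^0+g)$ almost surely.

Suppose that $\mathcal V_\rho$ equals a constant $a^2$. Using a countable dense set of $g$, we get $|\nabla\Phi|\equiv a$ almost surely. Then $\nabla^2\Phi\,\nabla\Phi=0$, so the gradient lines of $\Phi$ are straight, and

$$\Phi(t\nabla\Phi(0))=\Phi(0)+ta^2.$$

Since $\Phi$ is $a$-Lipschitz, it follows that

$$|\Phi(g)-\Phi(0)-ta^2|\le a\,|g-t\nabla\Phi(0)| .$$

Letting $t\to\pm\infty$ shows that $\Phi$ is affine. So the part of $\mathcal T$ that has degree two in $W^1$ vanishes. Its squared norm is

$$\sum_{l\ge2}\binom l2\rho^{2l-4}(1-\rho^2)^2\|\mathcal T_l\|_2^2>0,$$

which is a contradiction. ∎
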